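# Bergman and Szegő projections on Reinhardt and convex domains of infinite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the range of $L^p$ boundedness of the Bergman and Szegő projections on bounded pseudoconvex complete Reinhardt domains in $\mathbb C^2$. We also treat convex tubes, and construct smooth bounded convex domains in $\mathbb C^n$, $n\ge3$, whose Bergman projections are unbounded on $L^p$ for large $p$.

## 1. Introduction

This paper is about $L^p$ estimates for the Bergman and Szegő projections in the absence of a finite type condition. We settle the problem for complete Reinhardt domains in $\mathbb C^2$, and we show that the theorem of McNeal and Stein [15] on convex domains fails without finite type. The estimates come from the method used by Seeger and Wainger [22] for singular integrals along flat convex curves.

Let $\Omega\subset\mathbb C^2$ be a bounded pseudoconvex complete Reinhardt domain. The Bergman projection $P$ is the orthogonal projection of $L^2(\Omega)$ onto the holomorphic functions. When $\partial\Omega$ is of class $C^1$ we also consider the Szegő projection $S$. This is the orthogonal projection of $L^2(\partial\Omega)$, with surface measure, onto the closure of the holomorphic polynomials. Both operators are self-adjoint, so that boundedness on $L^p$ and on $L^{p'}$ are equivalent. Throughout, $1<p<\infty$.

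For small $|z_1|$, respectively small $|z_2|$, the domain is described by
$$|z_2|<e^{-\gamma_1(|z_1|)},\qquad\text{respectively}\qquad |z_1|<e^{-\gamma_2(|z_2|)}. \tag{1.1}$$
The functions $\gamma_j(t)$ are nondecreasing, convex in $\log t$, and bounded near $t=0$. Hence
$$g_j(t)=t\gamma_j'(t) \tag{1.2}$$
is nondecreasing and tends to $0$ with $t$. Derivatives of convex functions are taken from the right.

**Doubling Hypothesis (D.H.).** *There are $A>1$ and $t_0>0$ such that $g_j(At)\ge 2g_j(t)$ for $0<t\le t_0$ and $j=1,2$.*

The functions $g_j$ are allowed to vanish near $0$. No condition is imposed away from the coordinate axes.

**Theorem A.** *If (D.H.) holds, then $P$ is bounded on $L^p(\Omega)$ for all $1<p<\infty$. If (D.H.) fails, then $P$ is bounded on $L^p(\Omega)$ only for $p=2$. When $\partial\Omega$ is $C^1$, both statements also hold for $S$ on $L^p(\partial\Omega)$.*

**Corollary.** *(i) On every bounded convex complete Reinhardt domain in $\mathbb C^2$, the projection $P$ is bounded on $L^p$ for $1<p<\infty$. So is $S$ if the boundary is $C^1$.*

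*(ii) There is a bounded pseudoconvex complete Reinhardt domain in $\mathbb C^2$ with $C^\infty$ boundary on which $P$ and $S$ are bounded only on $L^2$.*

For smooth bounded domains, $L^p$ boundedness was proved by Phong and Stein [20] in the strongly pseudoconvex case. Pseudoconvex domains of finite type in $\mathbb C^2$ were treated by Nagel, Rosay, Stein and Wainger [18] and McNeal [14], and convex domains of finite type by McNeal and Stein [15], [16]. These proofs use a metric on the boundary whose balls have the doubling property. At points of infinite type the kernels behave differently, as shown for flat convex tubes by Halfpap, Nagel and Wainger [9].

Estimates in $L^2$ Sobolev spaces do not need finite type on smooth complete Reinhardt domains or smooth convex domains [4], [5]. On the other hand, $L^p$ estimates for $P$ can fail on worm domains [12], [2], and on the Lie ball [3], which is convex but not smooth. Zeytuncu [24] found complete Reinhardt domains in $\mathbb C^2$, again not smooth, on which $P$ is bounded only on $L^2$. Positive results for some special Reinhardt domains are due to Huo [11]; see [25] for a survey. To our knowledge it was not known whether $P$ is $L^p$ bounded on all smooth bounded convex domains, or on all smooth bounded pseudoconvex complete Reinhardt domains.

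**Tube domains.** In logarithmic coordinates a Reinhardt domain becomes a tube over a convex set, up to periods. We therefore begin with the model
$$\Omega_b=\{x+iy\in\mathbb C^n:\ y_n>b(y')\},\qquad n=d+1. \tag{1.3}$$
Here $b:\mathbb R^d\to\mathbb R$ is any convex function whose graph contains no line. As in [17], [9], the boundary is parametrized by $(s,x)\mapsto x+i(s,b(s))$, and $S$ is defined using the measure $ds\,dx$.

A *section* of $b$ is a nonempty bounded set of the form $\{b<\ell\}$ with $\ell$ affine. Let
$$\mathcal MF(s)=\sup_{C\ni s}\frac1{|C|}\int_C|F|, \tag{1.4}$$
where the supremum is over all sections containing $s$. Caffarelli and Gutiérrez [6] studied such operators when the Monge–Ampère measure of $b$ is doubling. We make no such assumption.

**Theorem B.** *(i) If $\mathcal M$ is bounded on $L^q(\mathbb R^d)$ for some $1<q\le2$, then the projections $S$ and $P$ of $\Omega_b$ are bounded on $L^p$ for $q\le p\le q'$.*

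*(ii) If $S$ is bounded on $L^p$ for some $p>2$, then $\mathcal M$ is of weak type $(r,r)$ with $r=p/(p-2)$.*

*In particular, $S$ is bounded on all $L^p$ if and only if $\mathcal M$ is. For $n=2$, both $S$ and $P$ are bounded on all $L^p$ for every $b$, with bounds depending only on $p$.*

**Higher dimensions.** For $n\ge3$ convexity alone is no longer enough. For domains of revolution the right condition is the one that governs Hilbert transforms along even convex curves [7].

**Theorem C.** *Let $n\ge3$ and $b(s)=\gamma(|s|)$, where $\gamma$ is convex, $\gamma(0)=0$, and $\gamma(t)>0$ for $t>0$. If there is $A>1$ with $\gamma'(At)\ge2\gamma'(t)$ for all $t>0$, then $S$ and $P$ are bounded on all $L^p$. Otherwise both are unbounded on $L^p$ for $p\ge\frac{3n-2}{n-2}$.*

**Theorem D.** *For every $n\ge3$ there is a bounded convex domain in $\mathbb C^n$, with $C^\infty$ boundary that is strongly convex except at one point, whose Bergman projection is unbounded on $L^p$ for all $p\ge\frac{3n-2}{n-2}$.*

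*Remark.* We do not decide whether $P$ is $L^p$ bounded on every smooth bounded convex domain in $\mathbb C^2$. Our positive results there require the Reinhardt or tube symmetry.

The scheme taken from [22] is the following. One makes a Littlewood–Paley decomposition in the variable dual to the vertical direction, and cuts each frequency band according to the slope of the convex graph. Each piece is dominated by a positive averaging operator, composed with a maximal operator in coordinates adapted to the graph. Positivity then converts scalar maximal bounds into the vector-valued bounds needed to add up the pieces, an idea going back to [19]. In our situation the adapted boxes are Macbeath regions [13].

The decomposition is set up in §2, and Theorem B is proved in §3. Theorem A is proved in §4. In §5 we prove the Corollary and Theorems C and D.

## 2. Preliminary decompositions and symbol estimates

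In §2 and §3, implicit constants may depend on $n$, $p$, the parameters $\delta$ and $c$ below, and the bounds in the hypotheses. They do not otherwise depend on $b$.

Put $D=\{y:y_n>b(y')\}$ and $\Gamma(s)=(s,b(s))$. Let $\Xi$ be the set of $\xi\in\mathbb R^n$ such that $\xi\cdot\Gamma(s)\to+\infty$ as $|s|\to\infty$. This is a nonempty cone on which $\xi_n>0$. It consists of exactly those $\xi$ for which $e^{-\xi\cdot\Gamma}\in L^2(\mathbb R^d)$.

We take Fourier transforms in $x$. A holomorphic function has transform $c(\xi)e^{-\xi\cdot y}$, and one obtains the well-known formula (cf. [17], [9])
$$\widehat{Sf}(\cdot,\xi)=\Pi_\xi\widehat f(\cdot,\xi). \tag{2.1}$$
Here $\Pi_\xi$ is the orthogonal projection of $L^2(\mathbb R^d)$ onto $e^{-\xi\cdot\Gamma}$ if $\xi\in\Xi$, and $\Pi_\xi=0$ otherwise.

In the coordinates $y=\Gamma(s)+\rho e_n$, $\rho>0$, we have $e^{-\xi\cdot y}=e^{-\xi\cdot\Gamma(s)}e^{-\xi_n\rho}$. Therefore
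$$P=SP_0, \tag{2.2}$$
where $S$ acts in $(s,x)$ and $P_0$ is the Bergman projection of the upper half plane, acting in $x_n+i\rho$. Since $P_0$ is bounded on every $L^p$, the operator $P$ is bounded on $L^p$ whenever $S$ is.

For $\xi\in\Xi$ choose a minimum point $s_\xi$ of $\xi\cdot\Gamma$, and set
$$y_\xi=\Gamma(s_\xi),\qquad \Psi_\xi(y)=\xi\cdot(y-y_\xi),\qquad \psi_\xi=\Psi_\xi\circ\Gamma.$$
Then $\Psi_\xi\ge0$ on $\overline D$. Define
$$C_\xi=\{\psi_\xi\le1\},\qquad \widehat C_\xi=\{y\in\overline D:\Psi_\xi(y)\le1\},\qquad R_\xi=\widehat C_\xi-\widehat C_\xi .$$
The sections of $b$ are the interiors of the sets $C_\xi$, and $\widehat C_\xi$ projects onto $C_\xi$. Let $|\cdot|_\xi$ be the norm with unit ball $R_\xi$, and let $\|\cdot\|_\xi$ be the dual norm. Note that $\|\xi\|_\xi=1$.

By convexity, for $h\ge1$,
$$\{y\in\overline D:\Psi_\xi\le h\}\subset y_\xi+h(\widehat C_\xi-y_\xi),\qquad |\{\psi_\xi\le h\}|\le h^d|C_\xi|. \tag{2.3}$$
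In particular $\int e^{-c\psi_\xi}\approx|C_\xi|$ for fixed $c>0$, and
$$|\zeta\cdot(y-y_\xi)|\le\|\zeta\|_\xi\max\{1,\Psi_\xi(y)\},\qquad y\in\overline D. \tag{2.4}$$

Fix $0<\delta\le1/4$.

**Lemma 2.1.** *Let $\xi\in\Xi$ and $\|\eta-\xi\|_\xi\le\delta$. Then $\eta\in\Xi$, $|\eta_n-\xi_n|\le\delta\xi_n$, and $\frac12R_\xi\subset R_\eta\subset2R_\xi$. Moreover, for $y\in\overline D$,*
$$(1-\delta)\Psi_\xi(y)-\delta\le\eta\cdot(y-y_\xi)\le\Psi_\eta(y)\le(1+\delta)\Psi_\xi(y)+2\delta. \tag{2.5}$$

**Proof.** By (2.4), $\eta\cdot(y-y_\xi)$ lies between $(1-\delta)\Psi_\xi-\delta$ and $(1+\delta)\Psi_\xi+\delta$. So $\eta\in\Xi$, and the minimum of this function on $\overline D$ lies in $[-\delta,0]$. This gives (2.5). It follows that $\Psi_\eta\le2$ on $\widehat C_\xi$ and $\Psi_\xi\le2$ on $\widehat C_\eta$, and (2.3) yields the inclusions. Finally $e_n/\xi_n\in R_\xi$, which gives the bound for $\eta_n$. ∎

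Thus $\Xi$ is open, and the norms $\delta^{-1}\|\cdot\|_\xi$ form a slowly varying metric on it. By [10, Theorem 1.4.10] there are points $\xi_\nu\in\Xi$ such that the balls
$$U_\nu=\{\xi:\|\xi-\xi_\nu\|_{\xi_\nu}<\delta\}$$
have bounded overlap. There are also nonnegative $\chi_\nu\in C_0^\infty(U_\nu)$ with $\sum\chi_\nu=1$ on $\Xi$ and
$$|(\zeta\cdot\nabla)^l\chi_\nu|\le C_l\|\zeta\|_{\xi_\nu}^l.$$
From now on we abbreviate the subscript $\xi_\nu$ to $\nu$. Let $\mathcal N_k$ be the set of $\nu$ with $2^k\le(\xi_\nu)_n<2^{k+1}$.

Let $c_\xi$ be the centroid of $C_\xi$, and define the *core*
$$E_\xi=c_\xi+\tfrac12(C_\xi-c_\xi).$$
For $s\in\mathbb R^d$ and $h>0$ let
$$B(s,h)=\{x\in\mathbb R^n:\ \Gamma(s)+he_n\pm x\in\overline D\}.$$
These are symmetric convex bodies. Since $D$ is convex and invariant under upward translations,
$$B(s,h)\subset B(s,h')\subset\frac{h'}{h}\,B(s,h),\qquad h\le h'. \tag{2.6}$$
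The next lemma shows that the boxes $R_\xi$ attached to a given point $s$ essentially form a nested family.

**Lemma 2.2.** *If $s\in E_\xi$, then*
$$\frac1{2n+1}R_\xi\subset B(s,1/\xi_n)\subset2R_\xi. \tag{2.7}$$

**Proof.** Let $y=\Gamma(s)+e_n/\xi_n$, so that $\Psi_\xi(y)=\psi_\xi(s)+1\le2$. If $y\pm x\in\overline D$, then both numbers $\Psi_\xi(y\pm x)$ lie in $[0,4]$. By (2.3), $2x\in4R_\xi$.

For the first inclusion recall the classical fact $-(C_\xi-c_\xi)\subset d\,(C_\xi-c_\xi)$. It implies
$$s+\tfrac1{2n}(C_\xi-C_\xi)\subset C_\xi.$$
Let $x=(x',x_n)\in R_\xi$ and $|t|=1/(2n+1)$. Then $x'\in C_\xi-C_\xi$ and $|\xi\cdot x|\le1$. By convexity,
$$\psi_\xi(s+tx')\le\psi_\xi(s)+2n|t|=\psi_\xi(s)+1-|t|\le\Psi_\xi(y+tx).$$
As $\xi_n>0$, this means that $y+tx\in\overline D$. ∎

**Corollary 2.3.** *If $\nu\in\mathcal N_k$ and $s\in E_\nu$, then each of the bodies $R_\nu$ and $B(s,2^{-k})$ lies in a fixed multiple of the other. Moreover, uniformly in $k$,*
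$$\sum_{\nu\in\mathcal N_k}\mathbf 1_{E_\nu}\lesssim1. \tag{2.8}$$

**Proof.** The first statement follows from (2.6) and (2.7). For the second, fix $s$ and use the norm dual to $B(s,2^{-k})$. Each $U_\nu$ with $\nu\in\mathcal N_k$ and $s\in E_\nu$ contains a ball of radius $\gtrsim\delta$ and lies within distance $O(1)$ of the origin. The $U_\nu$ have bounded overlap, so comparing volumes bounds their number. ∎

We shall consider symbols $m_\nu(\xi;s,s')$ which are smooth and compactly supported in $\xi\in U_\nu$ and satisfy, for some $c>0$,
$$|(\zeta\cdot\nabla_\xi)^lm_\nu(\xi;s,s')|\lesssim\|\zeta\|_\nu^l\,|C_\nu|^{-1}e^{-c\psi_\nu(s)-c\psi_\nu(s')},\qquad 0\le l\le n+1. \tag{2.9}$$

**Lemma 2.4.** *Let $a$ be a measurable function on $\mathbb R^d$ with $a\approx1$. Then*
$$m^a_\nu(\xi;s,s')=\chi_\nu(\xi)\,\frac{e^{-\xi\cdot(\Gamma(s)+\Gamma(s'))}\,a(s')}{\int e^{-2\xi\cdot\Gamma(t)}a(t)\,dt} \tag{2.10}$$
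*satisfies (2.9) with $c=1-2\delta$.*

**Proof.** The quotient is unchanged if $\Gamma$ is replaced by $\Gamma-y_\nu$. For $\xi\in U_\nu$ and $\|\zeta\|_\nu\le1$, (2.4) and (2.5) give
$$|(\zeta\cdot\nabla_\xi)^le^{-\xi\cdot(\Gamma-y_\nu)}|\lesssim(1+\psi_\nu)^le^{-(1-\delta)\psi_\nu}\lesssim e^{-(1-2\delta)\psi_\nu}.$$
Also $e^{-\xi\cdot(\Gamma-y_\nu)}\ge e^{-2}$ on $C_\nu$. The new denominator is therefore $\approx|C_\nu|$, and its derivatives are $O(|C_\nu|)$. The product rule finishes the proof. ∎

## 3. $L^p$-boundedness on tube domains

Given symbols as in (2.9), define $T_\nu$ by
$$\widehat{T_\nu f}(s,\xi)=\int m_\nu(\xi;s,s')\widehat f(s',\xi)\,ds'.$$
Our main estimate is the following.

**Proposition 3.1.** *Suppose that $\mathcal M$ is bounded on $L^q(\mathbb R^d)$, $1<q\le2$. Then all finite sums $\sum_\nu T_\nu$ are uniformly bounded on $L^p(\mathbb R^d\times\mathbb R^n)$ for $q\le p\le q'$.*

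We need two vector-valued inequalities. The first is the positivity argument of [22, Lemma 3.1].

**Lemma 3.2.** *Let $1<p\le2$, and let $A_k$ be positive linear operators with $\|\sup_kA_k|F|\|_p\le K\|F\|_p$. Then $\{F_k\}\mapsto\{A_kF_k\}$ has norm at most $K$ on $L^p(\ell^2)$.*

**Proof.** The bound on $L^p(\ell^p)$ is immediate. The bound on $L^p(\ell^\infty)$ follows from $|A_kF_k|\le A_k(\sup_j|F_j|)$. Now interpolate. ∎

For functions on $\mathbb R^d$ put
$$\langle F\rangle_\nu=\frac1{|C_\nu|}\int e^{-c\psi_\nu}F,\qquad \mathcal A_kF=\sum_{\nu\in\mathcal N_k}\langle F\rangle_\nu\mathbf 1_{E_\nu}.$$

**Lemma 3.3.** *Under the hypothesis of Proposition 3.1, the map $\{F_k\}\mapsto\{\mathcal A_kF_k\}$ is bounded on $L^p(\ell^2)$ for $q\le p\le q'$.*

**Proof.** Let $F\ge0$, and write $F_C$ for its average over a set $C$. The sets $C_{\nu,j}=\{\psi_\nu\le j\}$ are closures of sections. By (2.3),
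$$\langle F\rangle_\nu\lesssim\sum_{j\ge1}e^{-cj}j^dF_{C_{\nu,j}}. \tag{3.1}$$
Together with (2.8) this gives $\mathcal A_kF\lesssim\mathcal MF$. Lemma 3.2 therefore covers $q\le p\le2$.

For $p>2$ we use a weighted inequality. If $W\ge0$, then
$$\int_{E_\nu}W\lesssim j^d|E_\nu|\,W_{C_{\nu,j}},\qquad\text{and}\qquad W_{C_{\nu,j}}\le\mathcal MW\ \text{ a.e. on }C_{\nu,j}.$$
Set $G=F(\mathcal MW)^{1/2}$. By (2.8), (3.1) and the Cauchy–Schwarz inequality,
$$\int(\mathcal A_kF)^2W\lesssim\sum_{j\ge1}e^{-cj}j^{2d}\sum_{\nu\in\mathcal N_k}|E_\nu|\,(G_{C_{\nu,j}})^2\lesssim\int(\mathcal MG)^2\lesssim\int F^2\,\mathcal MW.$$
Apply this to $|F_k|$, sum in $k$, and take the supremum over $\|W\|_{(p/2)'}\le1$. Since $(p/2)'\ge p'\ge q$, the operator $\mathcal M$ is bounded on $L^{(p/2)'}$, and the lemma follows. ∎

**Proof of Proposition 3.1.** The hypothesis (2.9) is preserved under taking adjoints, so we may assume $q\le p\le2$.

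Integrate by parts in the direction of a vector $\zeta$ with $\|\zeta\|_\nu=1$ and $\zeta\cdot x=|x|_\nu$. Since $|U_\nu|\lesssim|R_\nu|^{-1}$, the kernel of $T_\nu$ satisfies
$$|K_\nu(s,s',x)|\lesssim|C_\nu|^{-1}e^{-c\psi_\nu(s)-c\psi_\nu(s')}\phi_\nu(x),\qquad \phi_\nu(x)=|R_\nu|^{-1}(1+|x|_\nu)^{-n-1}. \tag{3.2}$$
Define $\phi_{s,k}$ in the same way as $\phi_\nu$, with $B(s,2^{-k})$ in place of $R_\nu$. By Corollary 2.3, $\phi_\nu\approx\phi_{s,k}$ whenever $\nu\in\mathcal N_k$ and $s\in E_\nu$.

Let $L_k$ be a smooth Littlewood–Paley operator in $x_n$ whose multiplier equals $1$ on $[2^{k-1},2^{k+2}]$. By Lemma 2.1, $T_\nu=L_kT_\nu L_k$ for $\nu\in\mathcal N_k$. Put $f_k=|L_kf|$ and $g_k=|L_k^*g|$. Then (3.2) and $|C_\nu|=2^d|E_\nu|$ give
$$|\langle T_\nu f,g\rangle|\lesssim|C_\nu|\int(\phi_\nu*\langle f_k\rangle_\nu)\,\langle g_k\rangle_\nu\,dx\lesssim\int_{E_\nu}\int(\phi_{s,k}*\mathcal A_kf_k)\,\mathcal A_kg_k\,dx\,ds.$$
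Here $\mathcal A_k$ acts in $s$ and the convolutions act in $x$. Summing by means of (2.8), we obtain
$$\sum_\nu|\langle T_\nu f,g\rangle|\lesssim\Big\|\Big(\sum_k|\phi_{s,k}*\mathcal A_kf_k|^2\Big)^{1/2}\Big\|_p\Big\|\Big(\sum_k|\mathcal A_kg_k|^2\Big)^{1/2}\Big\|_{p'}. \tag{3.3}$$

Now fix $s$. For a function $F\ge0$ on $\mathbb R^n$,
$$\sup_k\phi_{s,k}*F(x)\lesssim\sum_{j\ge0}2^{-j}\sup_kF_{x+2^jB(s,2^{-k})}.$$
For each $j$ the symmetric convex bodies $2^jB(s,2^{-k})$ are nested, by (2.6). Vitali's covering argument shows that the corresponding maximal operator is of weak type $(1,1)$ with constant $3^n$. Hence $F\mapsto\sup_k\phi_{s,k}*F$ is bounded on $L^p(\mathbb R^n)$, uniformly in $s$.

We can therefore remove the convolutions from (3.3) by Lemma 3.2, with $s$ fixed. We then remove the operators $\mathcal A_k$ by Lemma 3.3, with $x$ fixed. The Littlewood–Paley inequality bounds what remains by $\|f\|_p\|g\|_{p'}$. ∎

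**Proof of Theorem B.** Take $\delta=1/4$ and $m_\nu=m_\nu^1$. By (2.1), $\sum T_\nu$ converges strongly to $S$ on $L^2$. Part (i) follows from Lemma 2.4, Proposition 3.1 and (2.2). When $d=1$ the sections are intervals, so $\mathcal M$ is dominated by the Hardy–Littlewood operator. This gives the last assertion of the theorem.

For part (ii) we combine a modulation argument (cf. [23, Ch. VII] and [8]) with the covering method of Córdoba and Fefferman [8].

Let $\xi^1,\dots,\xi^N\in\Xi$ be distinct, and write $C_i=C_{\xi^i}$. Let $F_i,G_i\ge0$ be bounded with compact support. Take a Schwartz function $\omega$ with $\|\omega\|_2=1$ and compactly supported Fourier transform. With random signs $\epsilon_i$, put
$$f=\omega(x/R)\sum_i\epsilon_ie^{i\xi^i\cdot x}F_i(s),\qquad g=\omega(x/R)\sum_i\epsilon_ie^{i\xi^i\cdot x}G_i(s).$$
By Plancherel's theorem and the continuity of $\xi\mapsto\Pi_\xi$ on $\Xi$,
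$$\lim_{R\to\infty}R^{-n}\langle Sf,g\rangle=\sum_i\langle\Pi_{\xi^i}F_i,G_i\rangle\gtrsim\sum_i(F_i)_{C_i}\int_{C_i}G_i.$$
We estimate $\|f\|_p\|g\|_{p'}$ on average by Khinchin's inequality. By duality,
$$\Big\|\Big(\sum_i((F_i)_{C_i})^2\mathbf 1_{C_i}\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_iF_i^2\Big)^{1/2}\Big\|_p. \tag{3.4}$$

Let $\mathcal F$ be a finite family of sets $C_\xi$ on each of which the average of $|F|$ exceeds $\lambda$. Go through $\mathcal F$ in any order. Select a set if more than the fraction $2^{-d-1}$ of it lies outside the sets already selected. Let $C_1,\dots,C_N$ be the selected sets and $U$ their union. Applying (3.4) to the indicator functions of the disjoint new parts gives $\|\sum\mathbf 1_{C_i}\|_{p/2}\lesssim|U|^{2/p}$. Consequently
$$|U|\le\lambda^{-1}\int|F|\sum_i\mathbf 1_{C_i}\lesssim\lambda^{-1}\|F\|_r|U|^{2/p},$$
that is, $|U|\lesssim\lambda^{-r}\|F\|_r^r$.

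It remains to show that the union of $\mathcal F$ has measure $O(|U|)$. Every $C_\xi\in\mathcal F$ satisfies $|C_\xi\setminus U|\le2^{-d-1}|C_\xi|$, and so $|E_\xi\cap U|\ge|E_\xi|/2$. If $E_\xi$ meets $E_\eta$ and $\xi_n\le\eta_n$, then (2.6) and (2.7) give $R_\eta\subset(4n+2)R_\xi$. Hence
$$C_\eta\subset c_\xi+(4n+3)(C_\xi-C_\xi),$$
and the set on the right has measure $O(|E_\xi|)$. Choose a subfamily with disjoint cores greedily, in order of increasing $\xi_n$. The union of $\mathcal F$ then has measure $\lesssim\sum|E_\xi\cap U|\le|U|$, the sum being over this subfamily. Every compact subset of $\{\mathcal MF>\lambda\}$ is covered by some family $\mathcal F$, so (ii) follows. ∎

## 4. Proof of Theorem A

In this section constants may depend on $\Omega$. Write $z_j=e^{ix_j-y_j}$ with $x\in\mathbb T^2$. The set
$$D=\{y\in\mathbb R^2:(e^{-y_1},e^{-y_2})\in\Omega\}$$
is convex. It is invariant under translation by the positive quadrant, and lies in a translate of that quadrant. Thus
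$$D=\{\Gamma(s)+\rho(1,1):s\in\mathbb R,\ \rho>0\},\qquad\Gamma(s)=(\Gamma_1,\Gamma_2)=(b(s)+s,\ b(s)-s),$$
where $b$ is convex and $|b'|\le1$. After a linear change of variables, §2 and §3 apply with $d=1$, so $\mathcal M$ is bounded on every $L^q$, $q>1$. In the present coordinates $\Xi$ is the open positive quadrant.

For large $s$ we have $\Gamma_2=\gamma_1(e^{-\Gamma_1})$. Setting $u(s)=g_1(e^{-\Gamma_1(s)})$, we find that almost everywhere
$$\Gamma_1'=\frac2{1+u},\qquad\psi_\xi'=\Gamma_1'\,(\xi_1-\xi_2u). \tag{4.1}$$
Here $u(s)\to0$ as $s\to+\infty$. The symmetric statements hold as $s\to-\infty$. In particular $b'(s)\to\pm1$ as $s\to\pm\infty$.

**Reduction to a family of boundary projections.** For a measurable function $a(s)\approx1$ let
$$d\sigma_a=a(s)e^{-4b(s)}\,ds\,dx.$$
We regard this as a measure on $\partial\Omega$, through $y=\Gamma(s)$. Let $S_a$ be the orthogonal projection of $L^2(\sigma_a)$ onto the closed span of the monomials $z^\alpha$, $\alpha\in\mathbb Z_{\ge0}^2$.

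Surface measure is $\sigma_a$ with
$$a=\big((\Gamma_1'/|z_2|)^2+(\Gamma_2'/|z_1|)^2\big)^{1/2}.$$
This is bounded below, since $|\Gamma_1'|+|\Gamma_2'|=2$. Suppose $\partial\Omega$ is $C^1$. By rotation invariance, the tangent hyperplanes at boundary points with $z_1=0$ contain the $z_1$-direction, so $\gamma_1'$ is bounded near $0$. Hence $|\Gamma_2'|/|z_1|=\Gamma_1'\gamma_1'(|z_1|)$ is bounded for large $s$. The same reasoning applies at the other axis. Thus $a\approx1$ and $S=S_a$.

For the Bergman projection write $z=\lambda w$ with $w\in\partial\Omega$ and $0<\lambda<1$. Lebesgue measure is then $2\lambda^3d\lambda\,d\sigma_1(w)$, and the monomials form an orthogonal basis of the Bergman space. Comparing Fourier coefficients in $x$, we see that
$$P=S_1P_0. \tag{4.2}$$
Here $P_0$ acts on each disc $\{\lambda w:|\lambda|<1\}$ as the Bergman projection for the measure $|\lambda|^2dA(\lambda)$. Its kernel is $\pi^{-1}\sum_{k\ge0}(k+2)(\lambda\bar\mu)^k=O(|1-\lambda\bar\mu|^{-2})$. The operator with kernel $|1-\lambda\bar\mu|^{-2}$ is bounded on the unweighted $L^p$ of the disc, by Schur's test. Since $|\lambda|\le1$, it follows that $P_0$ is bounded on $L^p(|\lambda|^2dA)$.

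**Sufficiency.** By (4.2) it is enough to bound $S_a$ on $L^p(\sigma_a)$. The doubling hypothesis enters only through the following lemma.

**Lemma 4.1.** *Assume (D.H.). For every $\delta>0$ there is $C_\delta$ such that*
$$2|s-s_\xi|\le(1+\delta)\psi_\xi(s)+C_\delta\qquad\text{for all } s\in\mathbb R,\ \xi\in[1,\infty)^2.$$

We postpone the proof. Put $\theta=1-2/p$, so that $|\theta|<1$. Replace $f$ by $F=e^{i(x_1+x_2)}e^{-4b/p}f$, for which $\|F\|_{L^p(ds\,dx)}\approx\|f\|_{L^p(\sigma_a)}$. Since $\Gamma_1+\Gamma_2=2b$, the operator $S_a$ becomes a Fourier multiplier on $\mathbb T^2$. At the frequency $\xi=\alpha+(1,1)$ it acts on functions of $s$ by the kernel
$$e^{2\theta(b(s)-b(s'))}\,\frac{e^{-\xi\cdot(\Gamma(s)+\Gamma(s'))}\,a(s')}{\int e^{-2\xi\cdot\Gamma(t)}a(t)\,dt}. \tag{4.3}$$
It vanishes at all frequencies outside $\mathbb N^2=\{1,2,\dots\}^2$.

Choose $\delta\le1/4$ so small that
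$$c=1-2\delta-|\theta|(1+\delta)^2>0,$$
and construct the cells $U_\nu$ with this $\delta$. Keep only the cells which contain a point $\xi^*\in\mathbb N^2$. For such a cell, Lemma 4.1 and (2.5) give
$$2|s-s_{\xi^*}|\le(1+\delta)^2\psi_\nu(s)+C.$$
Taking $s=s_\nu$ shows that $|s_\nu-s_{\xi^*}|\le C$. So the same inequality holds with $s_\nu$ in place of $s_{\xi^*}$ and a larger constant. As $b$ is $1$-Lipschitz,
$$e^{2\theta(b(s)-b(s'))}\lesssim\exp\big(|\theta|(1+\delta)^2(\psi_\nu(s)+\psi_\nu(s'))\big).$$
By Lemma 2.4, the symbols
$$m_\nu=e^{2\theta(b(s)-b(s'))}m_\nu^a$$
satisfy (2.9) with our constant $c$. Proposition 3.1 shows that their finite sums are uniformly bounded multipliers on $L^p(\mathbb R\times\mathbb R^2)$.

These multipliers are continuous in $\xi$ as operators on $L^2(\mathbb R)$. By de Leeuw's theorem, their restrictions to $\mathbb Z^2$ are multipliers on $L^p(\mathbb R\times\mathbb T^2)$ with the same bound. Indeed, the proof in [23, Ch. VII, Theorem 3.8] applies without change to trigonometric polynomials whose coefficients are bounded, compactly supported functions of $s$. On any given finite subset of $\mathbb Z^2$, a suitable finite sum of the $m_\nu$ coincides with the multiplier of $S_a$. Hence $S_a$ is bounded on $L^p(\sigma_a)$.

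**Necessity.** As in [24], we test on monomials. Suppose that $P$ or $S_a$ is bounded on $L^p$ for some $p\ne2$. Composing with the projection onto a Fourier mode shows that the rank one projections onto $z^\alpha$ are uniformly bounded. That is,
$$\|z^\alpha\|_p\|z^\alpha\|_{p'}\lesssim\|z^\alpha\|_2^2.$$
Since $\|z^\alpha\|^p_{L^p(\Omega)}=2(p|\alpha|+4)^{-1}\|z^\alpha\|^p_{L^p(\sigma_1)}$, in both cases we obtain
$$\|e^{-\psi_\xi+2\theta b}\|_{L^p(\mathbb R)}\|e^{-\psi_\xi-2\theta b}\|_{L^{p'}(\mathbb R)}\lesssim\int e^{-2\psi_\xi}\lesssim|C_\xi|,\qquad\xi\in\mathbb N^2. \tag{4.4}$$

Assume $|C_\xi|\ge1$. We integrate over unit subintervals of $C_\xi$ containing the points where $b$ is largest and smallest on $C_\xi$. This shows that the left side of (4.4) is $\gtrsim\exp(2|\theta|\operatorname{osc}_{C_\xi}b)$. Since $|b'|\ge1/2$ outside a bounded interval, the oscillation is at least $|C_\xi|/4-C$. As $\theta\neq0$, we conclude that
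$$\sup_{\xi\in\mathbb N^2}|C_\xi|<\infty. \tag{4.5}$$

Now suppose that (D.H.) fails, say for $g_1$, and let $L$ be a large integer. There are arbitrarily small $t$ with $g_1(e^{L^2}t)<2g_1(t)$, and for these $g_1(t)>0$. Divide $[t,e^{L^2}t]$ into $L$ intervals of logarithmic length $L$. On one of them $g_1$ varies by a factor at most $2^{1/L}$. Taking $t$ small enough, we obtain an interval $I$ of large values of $s$, with $|I|\ge L/2$, on which
$$u_0\le u\le2^{1/L}u_0,\qquad\text{where } 0<u_0\le1/L.$$
Take $\xi=(1,\lceil1/u_0\rceil)$. By (4.1), $|\psi_\xi'|\lesssim1/L$ on $I$. Since $\psi_\xi$ is convex, the same bound holds almost everywhere between $s_\xi$ and the endpoint of $I$ farthest from it. Therefore $|C_\xi|\gtrsim L$, which contradicts (4.5).

**Proof of Lemma 4.1.** Let $J$ be the set where $|\psi_\xi'|<2/(1+\delta)$. Then
$$\psi_\xi(s)\ge\frac2{1+\delta}\big(|s-s_\xi|-|J|\big),$$
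so it suffices to bound $|J|$.

Choose $s_0$ so large that, for $s\ge s_0$, formula (4.1) applies, $e^{-\Gamma_1}\le t_0$, and $\Gamma_1'\ge\max\{1,2/(1+\delta/2)\}$. For almost every $s\in J\cap[s_0,\infty)$ we then have
$$|\xi_1-\xi_2u(s)|<\kappa,\qquad\text{where }\kappa=\frac{1+\delta/2}{1+\delta}<1.$$
Because $\xi_1\ge1$, the values of $u$ at such points are positive, and their ratios are at most $(1+\kappa)/(1-\kappa)$. By (D.H.), $u$ drops by a factor of at least $2$ whenever $s\ge s_0$ increases by $\log A$. Thus $|J\cap[s_0,\infty)|$ is bounded independently of $\xi$. Large negative $s$ are handled in the same way, using $g_2$. ∎

This completes the proof of Theorem A.

## 5. Examples and higher dimensions

We use one fixed function for both counterexamples. Let $\beta\in C_0^\infty(1,2)$ be nonzero, with $0\le\beta\le1$. Define $\gamma_*$ on $[0,\infty)$ by $\gamma_*(0)=\gamma_*'(0)=0$ and
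$$\gamma_*''(t)=\sum_{j\ge1}2^{-j^3}\beta(2^{j^2+j}t). \tag{5.1}$$
Then $\gamma_*$ is smooth and convex, and vanishes to infinite order at $0$. Also $0<\gamma_*'(t)\le1$ for $t>0$. With $r_j=2^{-j^2}$, the derivative $\gamma_*'$ is constant on $[r_j/j,\,jr_j]$ for $j\ge2$.

**Proof of the Corollary.** If $\Omega$ is convex, then $e^{-\gamma_j}$ is concave, so $\gamma_j$ is convex. Hence $g_j(2t)\ge2g_j(t)$, and (i) follows from Theorem A.

For (ii) let $\Phi(t)=\int_0^t\gamma_*'(v)\,dv/v$ and
$$\Omega=\{|z_2|^2+\Phi(|z_1|)<1\}.$$
The function $\Phi$ increases to infinity. The function $\Phi(|z_1|)$ is smooth, with Laplacian $\gamma_*''(|z_1|)/|z_1|\ge0$. So $\Omega$ is a smooth bounded pseudoconvex complete Reinhardt domain. Here
$$g_1=\frac{\gamma_*'}{2(1-\Phi)}.$$
For large $j$ this function is positive and varies by a factor less than $2$ on $[r_j/j,jr_j]$. Thus (D.H.) fails. ∎

**Proof of Theorem C under the doubling condition.** By Theorem B it suffices to bound $\mathcal M$. After a rotation, the closure of a section has the form
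$$C=\{r\vartheta:\ r\ge0,\ \vartheta\in S^{d-1},\ mr(1-\vartheta_1)\le G(r)\},\qquad G(r)=c_0+mr-\gamma(r),$$
with $m\ge0$. The function $G$ is concave. The set $\{r\ge0:G(r)\ge0\}$ is an interval $[t_1,t_2]$, and $G(t_2)=0$. Let $v=t_2/(16A^2)$.

*Case 1: $t_1\ge v$.* Then $m>0$. Let $h=\max G$. The set $C$ lies in the polar box
$$t_1\le r\le t_2,\qquad 1-\vartheta_1\le h/(mt_1).$$
It contains all points with $G(r)\ge h/2$ and $1-\vartheta_1\le h/(2mt_2)$. By concavity, $G\ge h/2$ on at least half of $[t_1,t_2]$. So $|C|$ is comparable to the measure of the box.

*Case 2: $t_1<v$.* If $\gamma'(4v)\le m/2$, then $G(r)\ge m(r-v)/2\ge mr/4$ on $[2v,4v]$. Otherwise doubling gives $\gamma'(t_2/4)\ge2m$, so that $G(r)\ge m(t_2-r)\ge mr$ on $[t_2/4,t_2/2]$. Either way $|C|\gtrsim t_2^d$, while $C$ lies in the ball of radius $t_2$ about the origin.

Thus $\mathcal M$ is dominated by the Hardy–Littlewood operator plus the maximal operator over polar boxes. The latter is dominated by the composition of a maximal operator in $r$ and the maximal operator over caps of $S^{d-1}$. All of these are bounded on $L^q$ for $q>1$. ∎

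The remaining statements are proved by scaling to a model domain, as Barrett [1] did for the worm. Our model is the tube over the light cone,
$$\Lambda=\{x+iy\in\mathbb C^n:y_n>|y'|\}.$$
The failure of $L^p$ bounds on $\Lambda$ is due to Békollé and Bonami [3], and the convergence of kernels used below is Ramadanov's theorem [21]. We include both short arguments.

**Lemma 5.1.** *Let $n\ge3$. Suppose $\Omega_j\subset\Lambda$ are domains such that each compact subset of $\Lambda$ lies in $\Omega_j$ for all large $j$. If $p\ge\frac{3n-2}{n-2}$, then the $L^p$ norms of the Bergman projections $P_j$ of $\Omega_j$ are not bounded.*

**Proof.** By duality we may instead assume $1<p\le\frac{3n-2}{2n}$. Let $w=ie_n$, and let $K_j$ and $K$ be the Bergman kernels of $\Omega_j$ and $\Lambda$. Let $f\in C_0^\infty(\Lambda)$ be supported in a small ball about $w$, radial about $w$, and of integral $1$. By the mean value property, $P_jf=K_j(\cdot,w)$ for large $j$.

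Extended by zero, these functions are bounded in $L^2(\Lambda)$. Any weak limit of a subsequence is holomorphic, and the convergence is then locally uniform. The limit reproduces the value at $w$ of every square integrable holomorphic function on $\Lambda$. Hence it equals $K(\cdot,w)$. If the norms of the $P_j$ were bounded, Fatou's lemma would give $K(\cdot,w)\in L^p(\Lambda)$.

Now $K(z,w)=c\,\Delta(z-\bar w)^{-n}$, where $\Delta(z)=z_n^2-z_1^2-\dots-z_{n-1}^2$ (see [3]). By homogeneity and Lorentz invariance,
$$\int_{\mathbb R^n}|K(x+iy,w)|^p\,dx=c_p\,\Delta(y+e_n)^{n/2-np},\qquad0<c_p\le\infty.$$
On the set $|y'|<y_n<|y'|+1$ we have $\Delta(y+e_n)\approx1+|y'|$. Since $np-n/2\le n-1$, the integral over this set diverges. This is a contradiction. ∎

**Proof of Theorem C when doubling fails.** For each $j\ge2$ there is $t>0$ with $\gamma'(j^{2j}t)<2\gamma'(t)$. Dividing $[t,j^{2j}t]$ into $j$ geometric parts, we find $r>0$ with
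$$\gamma'(jr)\le2^{1/j}m,\qquad\text{where } m=\gamma'(r/j)>0.$$
Put $h=mr/j-\gamma(r/j)$. By convexity,
$$0\le h\le mr/j,\qquad \gamma(t)\ge mt-h\ \ (t\ge0),\qquad\gamma(t)\le2^{1/j}mt\ \ (0\le t\le jr). \tag{5.2}$$
Consider the complex affine map
$$\Theta_j(z',z_n)=(rz',\ rmz_n-ih).$$
By (5.2), the domain $\Theta_j^{-1}\Omega_b$ is contained in $\Lambda$. It contains all points with $|y'|\le j$ and $y_n>2^{1/j}|y'|+1/j$. Complex affine maps do not change the $L^p$ norm of the Bergman projection. So Lemma 5.1 shows that $P$ is unbounded on $L^p(\Omega_b)$ for $p\ge\frac{3n-2}{n-2}$. By (2.2), $S$ is unbounded too. ∎

**Proof of Theorem D.** With $\gamma_*$ as in (5.1), let
$$\Omega=\{z=x+iy\in\mathbb C^n:\ \gamma_*(|y'|)+|z|^2\gamma_*(|z|)-y_n<0\}. \tag{5.3}$$
The defining function is smooth and convex. It takes negative values, it tends to $+\infty$ at infinity, and its Hessian is positive definite for $z\ne0$. Hence $\Omega$ is a bounded convex domain with $C^\infty$ boundary, strongly convex except at the origin.

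Define $\Theta_j$ as above with $\gamma=\gamma_*$ and $r=r_j$. Then (5.2) holds, $m\le1$, and $r\to0$ as $j\to\infty$. Since $\Omega\subset\{y_n>\gamma_*(|y'|)\}$, we have $\Theta_j^{-1}\Omega\subset\Lambda$.

For $z$ in a fixed compact subset of $\Lambda$ we have $|\Theta_jz|=O(r)$. By (5.2),
$$|\Theta_jz|^2\gamma_*(|\Theta_jz|)=O(r^3m).$$
The value of the defining function at $\Theta_jz$ is therefore at most
$$rm\big(2^{1/j}|y'|+j^{-1}+O(r^2)-y_n\big),$$
which is negative for large $j$. Thus Lemma 5.1 applies to the domains $\Theta_j^{-1}\Omega$. Their Bergman projections all have the same $L^p$ norm as that of $\Omega$, so this norm is infinite for $p\ge\frac{3n-2}{n-2}$. ∎
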